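# Convergence of the Green–Kubo formula for an interacting quantum lattice gas coupled to thermal reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study interacting quantum particles on a $d$-dimensional lattice, $d\ge1$, at positive density. Each site is coupled through its occupation number to its own free Fermi field. The evolution is Hamiltonian and conserves the number of lattice particles. For every nonzero coupling and at high temperature, we prove that the Green–Kubo formula for the conductivity converges to a finite, strictly positive limit. No Markovian or kinetic limit is taken. We also show that density waves of wave number $k$ evolve on the time scale $k^{-2}$. The proof carries De Roeck's spectral deformation of the reservoir memory over to an extended system without a spectral gap.

**KEY WORDS:** Green–Kubo formula, Ohm's law, quantum diffusion, spectral deformation

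## 1 Introduction

### 1.1 Normal transport in quantum systems

Deriving the laws of Ohm, Fick and Fourier from Hamiltonian dynamics is a long-standing problem [2, 3]. For quantum systems coupled to reservoirs, two cases have been treated at fixed coupling:

1. For a finite system between reservoirs, the Green–Kubo formula for the conductance holds [4].
2. A single particle moving through an array of reservoirs diffuses [5, 6].

A conductor, however, contains a positive density of interacting particles. To our knowledge, it has remained open whether such a system has a finite, nonzero conductivity at positive temperature, even when every site is coupled to a reservoir that conserves the particle number. We answer this for a class of such models.

### 1.2 The Green–Kubo formula

Let $J$ be the total current in a volume $\Lambda$, let $\omega$ be the equilibrium state at inverse temperature $\beta$, and let $\tau_t$ be the dynamics. The conductivity is defined by
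$$\mathcal C(t):=\lim_{|\Lambda|\to\infty}\frac1{|\Lambda|}\operatorname{Re}\omega(J\,\tau_tJ),\qquad \sigma:=\beta\lim_{z\downarrow0}\int_0^\infty e^{-zt}\mathcal C(t)\,dt. \tag{1.1}$$
One has $\sigma=\infty$ for ballistic transport and $\sigma=0$ for an insulator. Transport is *normal* if the limit exists and $0<\sigma<\infty$.

### 1.3 Deforming the memory

Our starting point is an idea of De Roeck [1]. He encodes the dynamics of a small system in a transfer operator with an extra variable, which measures the length of the reservoir memory. The free motion in this variable is a shift. Conjugation with $e^{\delta R}$, where $R$ measures the variable, turns the shift into a strict contraction and uncovers an isolated eigenvalue.

In an extended system, memory is created everywhere, so the perturbation is proportional to the volume. The conservation law also excludes an isolated eigenvalue in the large volume limit. We therefore use a second-quantized $R$, built from operators that annihilate the *interacting* equilibrium state. We keep only the first order of the deformation,
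$$e^{\delta R}(-iL)e^{-\delta R}=-iL+\delta\, i[L,R]+\dots,$$
where $L$ generates the dynamics. The commutator $i[L,R]$ turns out to be comparable, uniformly in the volume, to the Dirichlet form of a dissipative lattice gas. Adding it changes the conductivity by a factor $e^{O(\delta)}$ at most.

### 1.4 Conventions and notation

Constants $c,C>0$ may change from line to line and never depend on the volume. Scalar products are linear in the second argument, and $\langle s\rangle=(1+s^2)^{1/2}$. For an observable $B$, we write $B_x$ for its translate by $x$ and $\dot B=i[H,B]$.

### 1.5 Outline

Section 2 contains the model and the results. Section 3 discusses their scope and the literature. Section 4 proves the theorems from four lemmas, of which Lemma 4.4 is the central one. These lemmas are proved in Section 5.

## 2 Model and results

### 2.1 The lattice gas

Let $\Lambda=(\mathbb Z/\ell\mathbb Z)^d$ with $\ell$ large. Each site carries a copy of $\mathbb C^2$, with raising and lowering operators $\sigma_x^\pm$ and occupation number $n_x=\sigma_x^+\sigma_x^-$. The lattice Hamiltonian is $\sum_x\Phi_x$, where $\Phi$ is self-adjoint and acts on finitely many sites of $\mathbb Z^d$.

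**Assumption 1 (Conservation law).** $\Phi$ commutes with $\sum_yn_y$.

**Assumption 2 (Time reversal).** $\Phi$ is a real matrix in the basis of occupation numbers.

**Assumption 3 (Hopping).** If two configurations differ by the jump of one particle to a neighbouring empty site, the matrix element of $\sum_x\Phi_x$ between them is nonzero.

Put $K_b=\sigma_x^+\sigma_y^-+\sigma_x^-\sigma_y^+$ for a nearest-neighbour bond $b=\{x,y\}$. The assumptions hold for $\kappa\sum_bK_b$ with $\kappa\neq0$, plus any finite-range interaction between the $n_x$. This includes the XXZ model in every dimension.

### 2.2 The reservoirs

To each site we attach a CAR algebra over $L^2(\mathbb R,d\xi)$, with fields $b_x,b_x^*$ and one-particle energy $\xi$. This describes a metallic lead with linearized dispersion. The algebra of observables is the tensor product over all sites. Fields at different sites thus commute, which is immaterial because the Hamiltonian is even in each of them.

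Let $g(\xi)=\pi^{-1/4}e^{-\xi^2/2}$, and let $H=H_0+V$ with
$$H_0=\sum_x\Big(\int\xi\,b_x^*(\xi)b_x(\xi)\,d\xi-\mu n_x\Big),\qquad V=\sum_xV_x,\quad V_x=\Phi_x+\lambda\,n_x\,b_x^*(g)b_x(g).$$
The formal operator $H_0$ generates a $C^*$-dynamics $\tau^0$. It has a unique $\beta$-KMS state $\omega_0$, which is a product state. Since $V$ is bounded, the perturbed dynamics $\tau$ exists and has a unique $\beta$-KMS state $\omega$ [7, Sections 5.2 and 5.4].

The current in the first direction is
$$J=\sum_xj_x,\qquad j=i\Big[\Phi,\sum_yy_1n_y\Big].$$

### 2.3 Results

**Theorem 2.1.** *Let Assumptions 1–3 hold and let $\lambda_0,\alpha>0$. There is $\beta_0=\beta_0(d,\Phi,\lambda_0,\alpha)>0$ such that, for*
$$0<|\lambda|\le\lambda_0,\qquad 0<\beta\le\beta_0,\qquad|\beta\mu|\le\alpha,$$
*both limits in (1.1) exist and $0<\sigma<\infty$.*

The second result concerns the density waves
$$\rho_k=(2/|\Lambda|)^{1/2}\sum_x\sin(kx_1)\,n_x,\qquad k\in(2\pi/\ell)\{1,2,\dots\}.$$

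**Theorem 2.2.** *Under the same conditions there are $c,C,z_0>0$ such that, for all large $\ell$ and $k^2\le z\le z_0$,*
$$c\,\frac{k^2}z\le z\int_0^\infty e^{-zt}\,\omega\big((\tau_t\rho_k-\rho_k)^2\big)\,dt\le C\,\frac{k^2}z .$$

In this averaged sense, $\rho_k$ is nearly constant for $t\ll k^{-2}$ and has changed by an amount of order one at $t\sim k^{-2}$.

**Corollary 2.3.** *Under the same conditions, the transported charge fluctuates diffusively:*
$$\lim_{t\to\infty}\lim_{\ell\to\infty}\frac1{2t|\Lambda|}\,\omega\Big(\Big(\int_0^t\tau_uJ\,du\Big)^2\Big)=\frac\sigma\beta .$$

## 3 Discussion

### 3.1 The assumptions

There is no condition on the ratio of $\lambda$ to the hopping, and $\beta_0$ does not shrink as $\lambda\to0$. The condition $\lambda\ne0$ cannot be dropped, since the isolated XX chain conserves $J$. Some restriction on the temperature is natural, since a superfluid phase is expected to have $\sigma=\infty$. The Gaussian form factor is used for its analyticity, its decay and its absence of zeros.

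### 3.2 What is not proved

The reservoirs absorb energy, so the results concern the transport of particles. They do not cover isolated lattice systems. We take (1.1) as the definition of the conductivity and do not construct driven steady states. Theorem 2.2 identifies the diffusive time scale, but it does not prove that $\rho_k$ obeys the heat equation.

### 3.3 Comparison with other works

Finite systems coupled to reservoirs are treated in [1, 4, 8]; see [9, 10] for recent accounts. Those perturbative arguments are not uniform in the size of the system. Diffusion at fixed coupling was proved in [5, 6] for independent reservoirs and in [11, 12] for a common thermal field. These four papers concern one particle, with both the coupling and the hopping small.

For many particles, diffusion or bounds on it are known when the reservoirs are replaced by a Lindblad generator [13, 14], and for classical stochastic lattice gases [15]. For interacting Hamiltonian systems one has the existence of conductivity measures [16] and lower bounds on diffusion constants [17, 18]. Neither excludes $\sigma=\infty$. The finite conductivity of graphene [19] is a zero-temperature result with a different origin.

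Besides the idea of [1], which descends from the complex translations of [8], we borrow the following.

- The differential inequality in Lemma 4.5 is Mourre's [20], in its form for weakly conjugate operators [21]. For its use with fields, and for corrections to the conjugate operator, see [22, 23].
- The symmetric embedding in Section 4.1 comes from the theory of noncommutative Dirichlet forms [24].
- Lemma 5.3 follows the method of Helffer and Sjöstrand [25].
- Lemma 4.3 adapts the moving-particle argument of Spohn and Yau [26].
- Section 4.6 adapts the resolvent method of Kipnis and Varadhan, as presented in [27].

The new ingredients are the volume-independent construction of $R$ and the comparison of conductivities that it yields.

## 4 Proof of Theorems 2.1 and 2.2

### 4.1 The dynamics on a Hilbert space

Let $\mathcal H=\bigotimes_x\mathcal H_x$ be the GNS space of $\omega_0$. Let $\pi$ and $\pi'$ be the commuting left and right actions of the observables, and let $L_0$ be the free Liouvillean. We use the following facts from the perturbation theory of KMS states [28]. The operator
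$$L=L_0+\pi(V)-\pi'(V)$$
implements $\tau_t$ in both $\pi$ and $\pi'$. The state $\omega$ is represented by a cyclic and separating unit vector $\Psi$ with $L\Psi=0$. For $B$ analytic in the relevant strip,
$$\pi(B)\Psi=\pi'(\tau_{-i\beta/2}B)\Psi. \tag{4.1}$$

Define
$$B^{\mathsf l}=\pi(\tau_{i\beta/4}B),\qquad B^{\mathsf r}=\pi'(\tau_{-i\beta/4}B),\qquad |F\rangle=F^{\mathsf l}\Psi .$$
Then $B^{\mathsf l}|F\rangle=|BF\rangle$, $B^{\mathsf r}|F\rangle=|FB\rangle$ and $iL|F\rangle=|\dot F\rangle$. The product $\langle F|F'\rangle$ is real for self-adjoint $F,F'$.

### 4.2 Derivations and the Dirichlet form

Let $\Theta_x$ be the unitary on $\mathcal H_x$ that implements $b_x\mapsto-b_x$ and fixes the free KMS vector. If $B$ has a definite parity in each reservoir, let $\Theta_B$ be the product of the $\Theta_x$ for which $B$ is odd, and put
$$\nabla_B=B^{\mathsf l}-B^{\mathsf r}\Theta_B .$$
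From now on, $[\cdot,\cdot]$ denotes the anticommutator when both entries are odd in the same reservoir. Direct computation gives $\nabla_B\Psi=0$, $i[L,\nabla_B]=\nabla_{\dot B}$, and the Leibniz inequality
$$\|\nabla_{BB'}\psi\|\le\|B^{\mathsf l}\|\,\|\nabla_{B'}\psi\|+\|B'^{\mathsf r}\|\,\|\nabla_B\psi\|. \tag{4.2}$$
Also $[\nabla_B,\nabla_{B'}]=\nabla_{[B,B']}$ if each of $B,B'$ is odd in at most one reservoir.

For $h\in\mathfrak h:=L^2(\mathbb R;\mathbb C^2)$, let
$$\varphi_x(h)=\int\big(h_1(\xi)b_x^*(\xi)+h_2(\xi)b_x(-\xi)\big)d\xi .$$
With $U_1=i\lambda n_0b_0^*(g)$ and $U_2=-i\lambda n_0b_0(g)$, the equation of motion is
$$\dot\varphi_x(h)=\varphi_x(i\xi h)+\sum_{p=1,2}\langle g,h_p\rangle U_{p,x}. \tag{4.3}$$

Put $\nu(\xi)=(2\cosh(\beta\xi/2))^{-1/2}$ and $D_x[f]=\nabla_{\varphi_x(\nu f)}$. Let $a_x[f]$ be the same operator with $\tau^0$ in place of $\tau$. By the choice of $\nu$, the $a_x[f]$ satisfy the CAR. They are the annihilation operators of the Araki–Wyss Fock space of the reservoir at $x$.

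The memory variable $s$ is the Fourier variable of $\xi$. We write
$$f(\xi)=(2\pi)^{-1/2}\int e^{is\xi}\check f(s)\,ds,\qquad D_x[f]=\sum_p\int\check f_p(s)D_{x,p}(s)\,ds,$$
and regard $D_x$ and $a_x$ as maps from $\mathcal H$ to $\mathfrak h\otimes\mathcal H$. Then (4.3) becomes a shift with a source:
$$i[L,D_{x,p}(s)]=\partial_sD_{x,p}(s)+G(s)\nabla_{U_{p,x}},\qquad G(s)=(2\pi)^{-1/2}\int e^{is\xi}g\nu\,d\xi. \tag{4.4}$$

Our Dirichlet form is $\|\psi\|_1^2=\langle\psi,\mathcal N\psi\rangle$, where
$$\mathcal N=\sum_x\big(D_x^*D_x+\nabla_{n_x}^*\nabla_{n_x}\big)+\sum_b\nabla_{K_b}^*\nabla_{K_b}.$$
At fixed $\ell$, it differs from the number operator $\mathsf N=\sum_xa_x^*a_x$ by a bounded operator; see (5.3).

### 4.3 The slow subspace

Let $P$ be the orthogonal projection onto the vectors $|f\rangle$ with $f$ a function of the occupation numbers. Put $X=\rho_k/k$. We also write $X$ for the vector $|X\rangle$. Since $\sin(kx_1)/k$ has bounded gradient, $\|X\|_1\le C$.

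**Lemma 4.1.** *We have $\omega(\dot X^2)\le C$. The limit $\mathcal C(t)$ exists, uniformly on compact sets. For $k=2\pi/\ell$, it equals $\lim_{\ell\to\infty}\operatorname{Re}\omega(\dot X\tau_t\dot X)$.*

**Lemma 4.2.** *We have $PLP=0$ and*
$$\|(1-P)\psi\|+\|P\psi\|_1+\|LP\psi\|\le C\|\psi\|_1 .$$
*Consequently,*
$$|\langle LP\psi,\psi'\rangle|\le C\|\psi\|_1\|\psi'\|_1. \tag{4.5}$$

The next lemma says that the Dirichlet form of a density wave cannot be removed by a small correction.

**Lemma 4.3.** *For small $k$ and all $\psi$, $\ \|\psi\|_1+k\|\psi-X\|\ge c$.*

### 4.4 Spectral deformation

Let $R_0=\sum_xa_x^*\,s\,a_x$.

**Lemma 4.4.** *For large $\ell$ there is a self-adjoint $R$ such that $R+R_0$ is bounded, $\mathcal D:=i[L,R]$ differs from $\mathsf N$ by a bounded operator, and*

1. $c\,\mathcal N\le\mathcal D\le C\mathcal N$;
2. $|\langle\psi',[\mathcal D,R]\psi\rangle|\le C\|\psi'\|_1\|\psi\|_1$;
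3. $X\in\operatorname{Dom}R$ *and* $|\langle RX,\psi\rangle|\le C\|\psi\|_1$.

*At fixed $\ell$, the operators $L-L_0$ and $\mathcal D-\mathsf N$ are norm differentiable under conjugation by $e^{i\theta R_0}$, and $R+R_0$ has bounded commutators with $L$ and $\mathsf N$.*

For $0\le\delta\le1$, let $Z=-iL+\delta\mathcal D$. For $\delta>0$, this is a bounded perturbation of the normal operator $-iL_0+\delta\mathsf N$, whose domain is $\operatorname{Dom}L_0\cap\operatorname{Dom}\mathsf N$. Both $Z$ and $Z^*$ are accretive. For $0<z\le1$, define
$$w=z(z+Z)^{-1}X,\qquad w^*=z(z+Z^*)^{-1}X,\qquad F_\delta(z)=z\operatorname{Re}\langle X,X-w\rangle .$$
Taking the scalar product of $(z+Z)w=zX$ with $w$ gives
$$F_\delta(z)=z\|w-X\|^2+\delta\langle w,\mathcal Dw\rangle. \tag{4.6}$$
The same identity holds with $w^*$.

**Lemma 4.5.** *For $\delta,\delta'\in[0,1]$,*
$$\sqrt{F_{\delta'}(z)}\le e^{C|\delta-\delta'|}\big(\sqrt{F_\delta(z)}+Cz\big).$$

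*Proof.* Let $\delta>0$. The group $e^{i\theta R_0}$ commutes with $\mathsf N$ and shifts $L_0$ by a multiple of $\mathsf N$. It therefore preserves $\operatorname{Dom}Z$, and the conjugated resolvent is differentiable in $\theta$. Hence $w,w^*\in\operatorname{Dom}R$, and we may evaluate
$$[Z,R]=-\mathcal D+\delta[\mathcal D,R]$$
between them. The result is
$$\langle w^*,\mathcal Dw\rangle=\delta\langle w^*,[\mathcal D,R]w\rangle-z\langle RX,w\rangle+z\langle w^*,RX\rangle .$$
The real part of the left side is $\partial_\delta F_\delta$. By (4.6), both $\|w\|_1^2$ and $\|w^*\|_1^2$ are at most $CF_\delta/\delta$. Lemma 4.4 now gives
$$|\partial_\delta F_\delta|\le CF_\delta+Cz\sqrt{F_\delta/\delta}.$$
Apply Gronwall's inequality to $\sqrt{F_\delta}$. The endpoint $\delta=0$ is included by strong resolvent convergence, since $\operatorname{Dom}L_0\cap\operatorname{Dom}\mathsf N$ is a core for $L$. ∎

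### 4.5 Proof of Theorem 2.2

Take $\delta=1$. Since $z(X-w)=Zw$, the bounds (4.5) and (4.6) give
$$F_1=\operatorname{Re}\langle X,Zw\rangle\le C\|X\|_1\|w\|_1\le C\sqrt{F_1}.$$
Lemma 4.3 and (4.6) give $c\le C(1+k/\sqrt z)\sqrt{F_1}$. By Lemma 4.5, if $z_0$ is small,
$$c\le F_\delta(z)\le C\qquad(0\le\delta\le1,\ k^2\le z\le z_0). \tag{4.7}$$

Let $m$ be the spectral measure of $L$ in the vector $|\dot X\rangle$. It is even, and the definition of $F_0$ gives $F_0(z)=\int z(z^2+E^2)^{-1}m(dE)$. Since $\pi(\dot X)\Psi=e^{\beta L/4}|\dot X\rangle$,
$$\tilde F(z):=\int_0^\infty e^{-zt}\operatorname{Re}\omega(\dot X\tau_t\dot X)\,dt=\int\frac{z\cosh(\beta E/2)}{z^2+E^2}\,m(dE).$$
Using $\cosh y-1\le y^2\cosh y$ and Lemma 4.1, we obtain
$$0\le\tilde F(z)-F_0(z)\le Cz. \tag{4.8}$$
The middle expression in Theorem 2.2 equals $2k^2\tilde F(z)/z$, so the theorem follows. ∎

### 4.6 Proof of Theorem 2.1 and Corollary 2.3

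Take $k=2\pi/\ell$. By Lemma 4.1, $\tilde F(z)$ converges as $\ell\to\infty$ to
$$F_\infty(z)=\int_0^\infty e^{-zt}\mathcal C(t)\,dt .$$
By (4.7) and (4.8), $c\le F_\infty(z)\le C$ for small $z$. It remains to prove convergence as $z\downarrow0$.

Fix $\delta>0$, and put $u_z=w-X$ and $u_z^*=w^*-X$. By (4.6), both vectors have norm at most $Cz^{-1/2}$ and seminorm $\|\cdot\|_1$ at most $C_\delta$. Since $u_z=-(z+Z)^{-1}ZX$, the resolvent identity gives
$$F_\delta(z)-F_\delta(z')=(z-z')\operatorname{Re}\langle u_z^*,u_{z'}\rangle. \tag{4.9}$$
Moreover, $zu_z^*=-Z^*w^*$. Lemmas 4.2 and 4.4 therefore give
$$|\langle zu_z^*,\psi\rangle|\le|\langle w^*,ZP\psi\rangle|+z\|u_z^*\|\,\|(1-P)\psi\|\le C_\delta\|\psi\|_1 .$$
By the Riesz theorem, $z\langle u_z^*,u_{z'}\rangle=\langle v_z,u_{z'}\rangle_1$ for some $v_z$ with $\|v_z\|_1\le C_\delta$, in the Hilbert space defined by $\|\cdot\|_1$.

Choose sequences $z_n,z_m'\downarrow0$ along which $F_\infty$ tends to its upper and lower limit, respectively. Pass to a subsequence of $\ell$ along which all $F_\delta(z_n)$, all $F_\delta(z_m')$ and all products $\langle\cdot,\cdot\rangle_1$ among the $v_{z_n},u_{z_m'}$ converge. The limiting Gram matrix is that of bounded sequences $\hat v_n,\hat u_m$ in some Hilbert space. Passing to subsequences, we may assume that they converge weakly to $\hat v,\hat u$.

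Since $|\langle\hat v_n,\hat u_m\rangle|\le C(z_n/z_m')^{1/2}$, we have $\langle\hat v,\hat u_m\rangle=0$ for all $m$. Hence
$$\lim_n\lim_m\langle\hat v_n,\hat u_m\rangle=\langle\hat v,\hat u\rangle=0 .$$
The term of (4.9) with prefactor $z'$ is $O((z'/z)^{1/2})$. Thus $F_\delta(z_n)-F_\delta(z_m')\to0$ when the limits are taken in the order $\ell,m,n$. Lemma 4.5 and (4.8) now yield
$$\limsup_{z\downarrow0}F_\infty(z)\le e^{C\delta}\liminf_{z\downarrow0}F_\infty(z),$$
with $C$ independent of $\delta$. Letting $\delta\downarrow0$ proves Theorem 2.1.

By Bochner's theorem, $\mathcal C$ is the Fourier transform of a finite even measure $m_\infty$. We have shown that
$$\int\frac z{z^2+E^2}\,m_\infty(dE)\to\sigma/\beta .$$
Karamata's Tauberian theorem for Stieltjes transforms gives $m_\infty([-r,r])\sim2r\sigma/(\pi\beta)$ as $r\downarrow0$. After rescaling $E$, this implies
$$\int\frac{1-\cos tE}{tE^2}\,m_\infty(dE)\to\sigma/\beta\qquad(t\to\infty),$$
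which is Corollary 2.3. ∎

## 5 Proof of the estimates

The constants in Sections 5.1–5.4 depend only on $d,\Phi,\lambda_0,\alpha$, unless they refer to a particular observable. We decrease $\beta_0$ finitely many times.

### 5.1 Locality

A *letter* is one of $n_x,K_b,\varphi_x(h),\sigma_x^\pm$, and a *word* is a product of letters. A word is *neutral* if it has no letter $\sigma_x^\pm$. A *polynomial* is a finite combination of words in which the components of every $h$ are polynomial multiples of $g$. On a box, the $n_x$ and $K_b$ generate all matrices that conserve the particle number. Hence $V_x$ is a neutral polynomial.

Give $\varphi_x(h)$ the weight $4(\|e^{|\xi|}h\|+\|h'\|)$ and every other letter the weight $4$. The weight of a word is the product of the weights of its letters, multiplied by $e^r$, where $r$ is the largest distance of its sites from $0$.

Let $\|B\|_*$ be the infimum of the total weight over all representations of $B$ as a combination of words, and let $\mathfrak W$ be the completion. Words are treated as formal expressions on $\mathbb Z^d$, multilinear in the $h$, and are evaluated on the torus afterwards. The expansions below thus do not depend on $\ell$.

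**Lemma 5.1.** *There is $t_0\in(0,1)$ with the following property. If $B$ is a polynomial with words of length at most $m$, then $\zeta\mapsto\tau_\zeta B\in\mathfrak W$ is analytic for $|\zeta|\le t_0$, and*
$$\|\tau_\zeta B-\tau^0_\zeta B\|_*\le(e^{Cm|\zeta|}-1)\|\tau^0_\zeta B\|_* .$$
*The expansion preserves neutrality and parities.*

*Proof.* For $|v|\le1$, the derivation $i[\tau_v^0V,\cdot]$ replaces a letter by words of length at most $m_0$ on nearby sites. It multiplies the weight by at most $C$. By the Leibniz rule, the $n$-th term of the Dyson series is bounded by
$$\frac{(C|\zeta|)^n}{n!}\,m(m+m_0)\cdots(m+(n-1)m_0)\,\|\tau^0_\zeta B\|_* .$$
The coefficients sum to $(1-Cm_0|\zeta|)^{-m/m_0}$. ∎

We take $\beta_0\le t_0$. For long real times we use an approximate flow.

**Lemma 5.2.** *Let $B$ be a neutral polynomial of definite parities, and let $T,\eta>0$. There is a continuous, piecewise polynomial curve $\Gamma$ on $[-T,T]$, with values in a finite-dimensional space of neutral polynomials of the same parities, such that*
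$$\Gamma(0)=B,\qquad\|\Gamma'(u)-\dot\Gamma(u)\|_*\le\eta .$$
*Here $\Gamma'=d\Gamma/du$ and $\dot\Gamma=i[H,\Gamma]$.*

*Proof.* For $|u|\le t_0/2$, take the Taylor polynomial of $\tau_uB$ of degree $n$. By Cauchy's estimate, its residual is at most $C_B(n+1)2^{-n}$. Restart at the endpoints. Since $t_0$ does not depend on $B$, finitely many steps suffice. ∎

Such a curve satisfies
$$\Gamma(u)-\tau_uB=\int_0^u\tau_{u-v}\big(\Gamma'(v)-\dot\Gamma(v)\big)\,dv. \tag{5.1}$$

We say that an operator $Y$ on $\mathcal H$ has *size at most $\gamma$ at $x$* if $Y=\sum_rY_r$, where all $Y_r$ have the same definite parities, $Y_r$ acts within distance $r$ of $x$, and
$$\sum_re^r\Big(\|Y_r\|+\sup_y\|\langle s\rangle[a_y,Y_r]\|+\sup_y\|\langle s\rangle[a_y,Y_r^*]\|\Big)\le\gamma .$$
Size is submultiplicative and invariant under adjoints. If $Y'$ has size at most $\gamma'$ at $y$, then
$$\|[Y,Y']\|\le2\gamma\gamma'e^{-|x-y|}. \tag{5.2}$$

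The operators $\pi(B_x)$ and $\pi'(B_x)\Theta_{B_x}$ have size at most $C\|B\|_*$ at $x$. Indeed, the bracket of $a_y$ with a field letter is its test function multiplied by $(1+e^{\pm\beta\xi})^{-1/2}$, up to reflection and conjugation. Multiplication by $s$ is differentiation in $\xi$.

Integrating (4.3) gives
$$\tau_\zeta\varphi_x(h)=\varphi_x(e^{i\zeta\xi}h)+\sum_p\int_0^\zeta\langle g,e^{i(\zeta-v)\xi}h_p\rangle\,\tau_vU_{p,x}\,dv .$$
With $\zeta=\pm i\beta/4$, this shows that
$$D_x=a_x+\int f_v\otimes Y_{x,v}\,dv. \tag{5.3}$$
Here the integration has total mass at most $C\beta$, the $f_v$ form a bounded family of Schwartz functions, and $Y_{x,v}$ has size at most $C$ at $x$. Consequently, for $Y$ of size at most $\gamma$ at $y$,
$$\|\langle s\rangle[D_x,Y]\|\le C\gamma e^{-|x-y|},\qquad\big\|\langle s\rangle\big([D_x,D_y^*]-\delta_{xy}\big)\big\|\le C\beta e^{-|x-y|}. \tag{5.4}$$
In the second bound, $[D_x,D_y^*]$ is the matrix of brackets of the components, acting on $\mathfrak h\otimes\mathcal H$.

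Finally, let $\beta$ be small. For a neutral letter $B$, the norms of $B^{\mathsf l}$ and $B^{\mathsf r}$ are then at most half its weight. Also $\|\nabla_{\varphi_x(h)}\psi\|\le\|h/\nu\|\,\|D_x\psi\|$. Iterating (4.2) and summing over translates gives, for neutral $B\in\mathfrak W$ of definite parities,
$$\sum_x\|\nabla_{B_x}\psi\|^2\le C\|B\|_*^2\,\|\psi\|_1^2. \tag{5.5}$$

### 5.2 Two spectral gaps

Let $q_x=\nabla_{n_x}^2$. Let $\tilde q_x|F\rangle=|F-\mathbb E_xF\rangle$, where $\mathbb E_x$ averages the two-level system at $x$ in the state $\omega_0$. Both operators are idempotent, and both are polynomials in left and right multiplications at $x$. With $\tau^0$ in place of $\tau$, they are orthogonal projections that act only on the two-level factor of $\mathcal H_x$. By Lemma 5.1, they differ from these projections by operators of size $C\beta$.

Consider the families $\mathcal E=\{D_x,q_x\}_x$ and $\tilde{\mathcal E}=\{D_x,\tilde q_x\}_x$, and put
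$$\mathcal M=\sum_{e\in\mathcal E}e^*e,\qquad\tilde{\mathcal M}=\sum_{e\in\tilde{\mathcal E}}e^*e .$$
Note that $\mathcal M\le C\mathcal N$.

**Lemma 5.3.** *For small $\beta$, we have $\mathcal M\ge\frac12(1-P)$. If $Y,Y'$ have sizes at most $\gamma,\gamma'$ at $x,y$, then*
$$\big|\langle Y'\Psi,Y\Psi\rangle-\langle Y'\Psi,\Psi\rangle\langle\Psi,Y\Psi\rangle\big|\le C\gamma\gamma'e^{-|x-y|/2}. \tag{5.6}$$
*The same holds when each $V_x$ is replaced by $t_xV_x$ with $t_x\in[0,1]$.*

*Proof.* Within either family, all brackets $[e,e']$ vanish. For $e\ne e'$, and also for $e=e'=D_x$, moving $e$ past $e'^*$ gives
$$\langle e^*e\psi,e'^*e'\psi\rangle=\|ee'\psi\|^2+\langle e\psi,[e,e'^*]e'\psi\rangle ,$$
with summation over components. For an idempotent $e$, we have $\|e^*e\psi\|\ge\|e\psi\|$. By (5.2) and (5.4),
$$\operatorname{Re}\langle e^*e\psi,\mathcal M\psi\rangle\ge\|e\psi\|^2-C\beta\sum_{e'}\exp(-\operatorname{dist}(e,e'))\,\|e\psi\|\,\|e'\psi\|. \tag{5.7}$$
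The same holds for $\tilde{\mathcal M}$. Summing over $e$ gives $\mathcal M^2\ge\mathcal M/2$ and $\tilde{\mathcal M}^2\ge\tilde{\mathcal M}/2$ for small $\beta$.

These gaps persist along the interpolation $tV$, $0\le t\le1$, under which both operators change continuously in norm. Their kernels therefore have the same dimensions as at $t=0$, namely $2^{|\Lambda|}$ and $1$. Hence $\ker\mathcal M=\operatorname{Ran}P$ and $\ker\tilde{\mathcal M}=\mathbb C\Psi$.

For (5.6), solve $\tilde{\mathcal M}\psi=Y\Psi-\langle\Psi,Y\Psi\rangle\Psi$. Since $e\Psi=0$,
$$\|eY\Psi\|=\|[e,Y]\Psi\|\le C\gamma\exp(-\operatorname{dist}(e,x)).$$
By (5.7),
$$\|e\psi\|\le\|eY\Psi\|+C\beta\sum_{e'}\exp(-\operatorname{dist}(e,e'))\,\|e'\psi\| .$$
Taking a weighted supremum gives $\|e\psi\|\le C\gamma\exp(-\operatorname{dist}(e,x)/2)$. The covariance equals $\sum_e\langle eY'\Psi,e\psi\rangle$, and (5.6) follows. Translation invariance was not used. ∎

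### 5.3 Proof of Lemmas 4.1 and 4.2

By Assumption 2, complex conjugation of matrices and of test functions is an antilinear automorphism that reverses $\tau_t$. By uniqueness, it sends $\omega$ to its complex conjugate. For real functions $f,f'$ of the occupation numbers, $\dot f'$ is self-adjoint and changes sign under this map. Thus $\langle f|\dot f'\rangle$ is both real and imaginary, so it vanishes. This proves $PLP=0$. In the same way, $\omega(i[\Phi_x,n_y])=0$.

*Proof of Lemma 4.1.* Let $B$ be a polynomial. Multiply the $V_x$ with $|x|>r$ by $t\in[0,1]$. The derivative of $\omega(B)$ in $t$ is
$$-\sum_{|x|>r}\int_0^\beta\big(\omega(B\,\tau_{iv}V_x)-\omega(B)\omega(V_x)\big)\,dv .$$
By (5.6), this is $O(e^{-cr})$ uniformly in $\ell$. At $t=0$, the expectation does not depend on $\ell$ for large $\ell$. So $\omega(B)$ converges as $\ell\to\infty$.

Consider the seminorm
$$\sup_{\sum_x|c_x|^2=1}\Big\|\sum_xc_x\,\pi\big(B_x-\omega(B)\big)\Psi\Big\| .$$
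It is invariant under $\tau_t$, and by (5.6) it is at most $C\|B\|_*$. By (5.1), $\tau_tj$ can be approximated in this seminorm by polynomials, uniformly in $\ell$ and for bounded $t$. Covariances of polynomials converge as $\ell\to\infty$ and decay exponentially, uniformly in $\ell$. This proves that $\mathcal C(t)$ exists.

Expanding $\sin(ky_1)$ on the support of $\Phi_x$ gives
$$\pi(\dot X)\Psi=(2/|\Lambda|)^{1/2}\sum_x\cos(kx_1)\,\pi(j_x)\Psi+O(k),$$
where the same seminorm bound controls the error. Hence $\omega(\dot X^2)\le C$. For $k=2\pi/\ell$, the modulation multiplies the covariance at separation $x$ by $\cos(kx_1)\to1$. The limit is therefore again $\mathcal C(t)$. ∎

*Proof of Lemma 4.2.* The bound on $(1-P)\psi$ follows from Lemma 5.3.

Let $S_b=K_b+n_xn_y+(1-n_x)(1-n_y)$ be the exchange on $b=\{x,y\}$, and put
$$\partial_b=1-S_b^{\mathsf l}S_b^{\mathsf r}=S_b^{\mathsf l}\nabla_{S_b}.$$
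This operator preserves $\operatorname{Ran}P$, and on that space $\nabla_{K_b}=S_b^{\mathsf l}\partial_b$. Hence $\|P\psi\|_1^2\le C\sum_b\|\partial_bP\psi\|^2$.

Let $\chi=\mathcal M^{-1}(1-P)\psi$. Since $Pe^*=0$ for $e\in\mathcal E$,
$$\partial_bP\psi=P\partial_b\psi-\sum_{e\in\mathcal E}P[\partial_b,e^*]\,e\chi .$$
The commutators decay exponentially, and $\sum_e\|e\chi\|^2\le2\|(1-P)\psi\|^2$. Schur's test and (5.5) give $\|P\psi\|_1\le C\|\psi\|_1$.

Finally, $LP\psi=\sum_y\nabla_{\Phi_y}P\psi$ is orthogonal to $\operatorname{Ran}P$. The $y$-th term is annihilated by every $D_x$, and by $q_x$ unless $x\in\operatorname{supp}\Phi_y$. Therefore
$$\|LP\psi\|^2\le2\sum_x\|q_xLP\psi\|^2\le C\sum_y\|\nabla_{\Phi_y}P\psi\|^2\le C\|P\psi\|_1^2 .\qquad\blacksquare$$

### 5.4 Proof of Lemma 4.3

By Lemma 4.2 and $PX=X$, we may assume that $\psi=|f\rangle$ with $f$ a function of the occupation numbers. We write $y+m$ for the site $m$ steps from $y$ in the first direction.

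*Long occupied segments are rare.* Let $Q$ be a projection that depends on occupation numbers other than $n_x$. By (4.1),
$$\omega(Qn_x)=\|\pi(Q(1-n_x))\,\pi'(\tau_{-i\beta/2}\sigma_x^-)\Psi\|^2\le C\,\omega(Q(1-n_x)).$$
The same holds with $n_x$ and $1-n_x$ exchanged. So conditional occupation probabilities lie in $[1-\theta_0,\theta_0]$ for some $\theta_0<1$.

Let $W$ be a product of one-site matrix units on $m+1$ consecutive sites, all but at most three of which equal $n_x$. Then
$$\omega(W^*fW)=\langle Y_W\Psi,\psi\rangle,\qquad Y_W=\pi(\tau_{-i\beta/4}W)\,\pi'(\tau_{i\beta/4}W^*).$$
Applying Lemma 5.1 to each factor gives $\|\tau_{iv}W\|\le C(1+C\beta)^m$ for $|v|\le\beta$. Moreover,
$$\|\pi(\tau_{-i\beta/4}W)\Psi\|^2\le\omega(W^*W)^{1/2}\,\|\tau_{-i\beta/2}W\| .$$
For small $\beta$ it follows that
$$\|Y_W\Psi\|\le C\theta^m\quad\text{for some }\theta<1. \tag{5.8}$$

Suppose that a difference of two such functionals vanishes at $f=1$. Its representing vector is then orthogonal to $\Psi$. Since $Y_W$ has size at most $C^{m+1}$, the scalar product of two translates at distance $r$ is at most $C\min(\theta^{2m},C^me^{-r/2})$, by (5.6). Hence a sum of translates with coefficients $c_y$ has norm at most
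$$C(m+1)^{d/2}\theta^m\Big(\sum_y|c_y|^2\Big)^{1/2}. \tag{5.9}$$

*Moving a hole.* Let $p=\lfloor\ell/2\rfloor$ and $\Delta_xf=f|_{n_x=1}-f|_{n_x=0}$. Define
$$I_{y,m}=n_y\cdots n_{y+m-1}(1-n_{y+m}),\qquad I'_{y,m}=(1-n_y)I_{y+1,m-1},$$
$$A_y(f)=\sum_{m=0}^{p-1}\omega(I_{y,m}\Delta_{y+m}f),\qquad T_y(f)=\sum_{m=1}^p\omega\big(I'_{y,m}(\Delta_{y+m}f-\Delta_yf)\big).$$
Since $I_{y+1,m-1}=I_{y,m}+I'_{y,m}$,
$$T_y(f)=A_{y+1}(f)-A_y(f)-\omega(I_{y,p}\Delta_{y+p}f)+\omega\big((1-n_y)n_{y+1}\cdots n_{y+p}\Delta_yf\big). \tag{5.10}$$
We estimate the functional $T=|\Lambda|^{-1/2}\sum_y\cos(ky_1)T_y$ in three ways.

First, sum (5.10) by parts and apply (5.9). The last two terms are exponentially small in $\ell$, and $k\ge2\pi/\ell$. This gives $|T(f)|\le Ck\|\psi\|$.

Second, on the event $I'_{y,m}=1$, the difference $\Delta_{y+m}f-\Delta_yf$ compares two configurations with a single hole in $[y,y+m]$, located at opposite ends. Moving the hole one step at a time writes it as a sum of $m$ bond differences. By (5.8),
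$$|T_y(f)|\le C\sum_m\theta^m\sum_{b\subset[y,y+m]}\|\partial_b\psi\| ,$$
so that $|T(f)|\le C\|\psi\|_1$.

Third, a direct computation gives
$$T(X)=\sum_{m=1}^p\omega(I'_{0,m})\frac{\sin km}{\sqrt2\,k}.$$
The first term is bounded below, the terms with $km\le\pi$ are nonnegative, and the remaining terms are exponentially small in $1/k$. So $T(X)\ge c$ for small $k$.

Combining these bounds,
$$c\le|T(f)|+|T(X-f)|\le C\|\psi\|_1+Ck\|\psi-X\| .\qquad\blacksquare$$

### 5.5 Proof of Lemma 4.4

We write $\nabla_B\psi$ for the family $(\nabla_{B_x}\psi)_x$ with its $\ell^2$ norm, and likewise $D\psi$. The component index $p$ is suppressed and included in this norm.

**Step 1: A growth bound.** In the integrated form of (4.4), the shift is an isometry and the source is bounded by (5.5). The time derivatives of $\nabla_{n_x}$ and $\nabla_{K_b}$ are also bounded by (5.5). Gronwall's inequality gives
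$$\|e^{itL}\psi\|_1\le e^{c_1|t|}\|\psi\|_1 ,$$
with $c_1\ge1$ independent of $\beta$. Consequently,
$$\|\nabla_{\tau_uB}\psi\|\le Ce^{c_1|u|}\|B\|_*\|\psi\|_1. \tag{5.11}$$

Put $c_2=c_1+2$. Our last condition on $\beta_0$ is $\beta_0\le1/c_2$. Since $\nu$ is analytic in $|\operatorname{Im}\xi|<\pi/\beta$, we then have $|G(s)|\le Ce^{-c_2|s|}$. From here on, constants may depend on $\beta$ and $\lambda$.

**Step 2: Incoming and outgoing fields control the Dirichlet form.** Fix $\psi$ and put $\gamma(u)=\nabla_{\tau_uU}\psi$. By (5.11), the norms of $\gamma,\gamma',\gamma''$ are at most $Ce^{c_1|u|}\|\psi\|_1$. Define
$$\hat D^\pm(s)\psi=D(s)\psi+\int_0^{\pm\infty}G(s-u)\gamma(u)\,du .$$
Then $(\hat D^+-\hat D^-)\psi=G*\gamma$.

For $M>0$, choose a smooth nonincreasing function $\vartheta$ with $\vartheta(s)+\vartheta(-s)=1$, equal to $\frac12$ on $[-M,M]$ and to $0$ on $[M+1,\infty)$. Put
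$$m_+(s)=-\int_s^\infty\vartheta,\qquad m_-(s)=-m_+(-s).$$
Then $m_++m_-=s$ and $m_\pm'(s)=\vartheta(\pm s)$. Let
$$\mathcal Q^2=\sum_\pm\int m_\pm'(s)\,\|\hat D^\pm(s)\psi\|^2ds .$$
We claim that, for $M$ large,
$$\mathcal Q\ge c\|\psi\|_1. \tag{5.12}$$

Introduce
$$\Xi(\gamma)=\|\gamma(0)\|+\|\gamma'(0)\|+\int e^{-c_2|u|}\|\gamma(u)\|\,du .$$
Using $\hat D^+$ for $s<0$ and $\hat D^-$ for $s>0$, we get $\|D\psi\|\le C(\mathcal Q+\Xi(\gamma))$. Next, the CAR give
$$i\lambda\,n_0=[U_1,b_0(g)],\qquad i\lambda\,\dot n_0=\big[\dot U_1-i\lambda n_0\big(b_0^*(i\xi g)+U_1\big),\,b_0(g)\big],$$
where both brackets are anticommutators.

By Assumption 3, $K_b$ is a polynomial in $\dot n_x$, for $x\in b$, and finitely many $n_y$. To see this, multiply $\dot n_x$ on the two sides by projections onto local configurations that differ by the exchange on $b$. Then divide by the nonzero matrix element and sum over configurations.

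Since $\lambda\ne0$, the Leibniz inequality now yields
$$\|\psi\|_1\le C\big(\mathcal Q+\Xi(\gamma)\big), \tag{5.13}$$
with $C$ independent of $M$.

It remains to recover $\gamma$ from $G*\gamma$. Let $\phi_\eta$ have Fourier transform $e^{-(\eta\xi)^4}$, so that $\int\phi_\eta=1$. The function $\phi_1$ decays faster than any exponential. The bounds on $\gamma'$ and $\gamma''$ therefore give
$$\Xi(\gamma-\phi_\eta*\gamma)\le C\eta\|\psi\|_1 .$$
The quotient $e^{-(\eta\xi)^4}/(g\nu)$ is analytic and rapidly decreasing in $|\operatorname{Im}\xi|\le c_2$. Hence $\phi_\eta=h_\eta*G$, with $|h_\eta(s)|+|h_\eta'(s)|\le C_\eta e^{-c_2|s|}$.

Split $G*\gamma$ at $|s|=M$. The inner part has $L^2$ norm at most $2\mathcal Q$. The outer part is bounded pointwise by $Ce^{c_1|s|}\|\psi\|_1$. Thus
$$\Xi(\gamma)\le C_\eta\mathcal Q+(C\eta+C_\eta e^{-M})\|\psi\|_1 .$$
Insert this in (5.13), and choose first $\eta$ small and then $M$ large. This proves (5.12). We keep $M$ fixed from now on.

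**Step 3: Definition of $R$.** Let $\Gamma$ be the curve of Lemma 5.2 for $B=U$, with parameters $T$ and $\eta\le1$. Define
$$D^\pm(s)=D(s)+\int_0^{\pm T}G(s-u)\nabla_{\Gamma(u)}\,du,\qquad R=-\sum_\pm\int m_\pm(s)\,D^\pm(s)^*D^\pm(s)\,ds .$$
An integration by parts cancels the source in (4.4). It leaves $i[L,D^\pm]=\partial_sD^\pm+E^\pm$, where
$$E^\pm(s)=G(s\mp T)\nabla_{\Gamma(\pm T)}+\int_0^{\pm T}G(s-u)\nabla_{\dot\Gamma(u)-\Gamma'(u)}\,du .$$
Therefore
$$\langle\psi,\mathcal D\psi\rangle=\sum_\pm\int\Big(m_\pm'\|D^\pm\psi\|^2-2m_\pm\operatorname{Re}\langle D^\pm\psi,E^\pm\psi\rangle\Big)ds. \tag{5.14}$$

By (5.1) and (5.11),
$$\|\nabla_{\Gamma(u)}\psi-\gamma(u)\|\le C\eta\,e^{c_1|u|}\|\psi\|_1 .$$
The function $m_\pm$ is supported in $\pm s\le M+1$, and $|m_\pm|\le C\langle s\rangle$. On this support, the $L^2$ norm of $D^\pm\psi$ is at most $C\|\psi\|_1$. The $L^2$ norms of $(D^\pm-\hat D^\pm)\psi$ and of $m_\pm E^\pm\psi$ are at most $C(\eta+e^{-T})\|\psi\|_1$. These constants do not depend on $T$ or $\eta$.

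So (5.14) differs from $\mathcal Q^2$ by at most $C(\eta+e^{-T})\|\psi\|_1^2$. We fix $T$ large and $\eta$ small, and statement 1 follows from (5.12).

**Step 4: The structure of $R$ and $\mathcal D$.** Since $\Gamma$ takes values in a finite-dimensional space,
$$R=\sum_x\Big(-D_x^*sD_x+\sum e_x^*e_x'\Big),\qquad\mathcal D=\sum_x\Big(D_x^*D_x+\sum e_x^*e_x'\Big). \tag{5.15}$$
The inner sums run over finite lists of pairs that do not depend on $\ell$. Each $e_x$ or $e_x'$ is either $D_x[f]$ with $f$ a Schwartz function, or $\nabla_{B_x}$ with $B$ a neutral polynomial that is odd in the reservoir at $0$ and even in the others. These operators have bounded size at $x$, and
$$\sum_x\|e_x\psi\|^2\le C\|\psi\|_1^2 .$$

At fixed $\ell$, (5.3) shows that $R+R_0$ and $\mathcal D-\mathsf N$ are bounded. Like $L-L_0$, they are absolutely convergent combinations of products of spin operators, parities, and creation and annihilation operators with smooth test functions. Commuting with $R_0$ or $\mathsf N$ acts on one test function at a time, and our weights keep the sums convergent. Commuting with $L$ differentiates the underlying observables in time. This gives the regularity asserted in the lemma.

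Since $D_xX=0$, (5.3) also shows that $X\in\operatorname{Dom}R_0$. Moreover,
$$|\langle RX,\psi\rangle|\le\sum_x\sum\|e_x'X\|\,\|e_x\psi\|\le C\|X\|_1\|\psi\|_1 .$$
This is statement 3.

**Step 5: The double commutator.** Expand $[\mathcal D,R]$ using (5.15), and consider the commutator of a term at $x$ with a term at $y$. If $|x-y|$ exceeds a fixed radius, the annihilators at $x$ commute exactly with those at $y$. The normally ordered quartic terms then cancel:
$$[e_1^*e_2,\,e_3^*e_4]=e_1^*[e_2,e_3^*]e_4-e_3^*[e_4,e_1^*]e_2. \tag{5.16}$$
This also holds componentwise for the terms $D^*D$ and $D^*sD$. By (5.2) and (5.4), the middle factors are $O(e^{-|x-y|})$, even when multiplied by $s$. Schur's test bounds the sum of these terms by $C\|\psi'\|_1\|\psi\|_1$.

For the boundedly many $y$ near $x$, there are three cases.

- Neither term contains the vector operator $D$. Each of the two products then has the form $e^*Ye'$ with $Y$ bounded, and can be estimated separately.
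- Both terms contain $D$. Then (5.16) still holds, because $[D_x,D_y]=0$. For $x=y$, the identity in $[D_x,D_x^*]$ commutes with $s$ and cancels. The remainder is bounded by (5.4).
- One term is $D_x^*\hat mD_x$ with $\hat m\in\{1,s\}$, and the other is $e_y^*e_y'$. Move $D_x$ past $e_y^*$ and $e_y'$ in one product, and do the adjoint operation in the other. The term $(e_yD_x)^*\hat m\,(e_y'D_x)$ appears in both products and cancels. Each remaining term contains $\hat m[D_x,e^*]$, $\hat m[D_x,e]$ or an adjoint of these, with $e\in\{e_y,e_y'\}$. The first is bounded by (5.4). The second is a finite sum of square-integrable functions tensored with derivations $\nabla_{B'}$, with $B'$ a neutral polynomial.

In each case, every surviving term is a bounded operator placed between two annihilators that are controlled by $\|\cdot\|_1$. Summing over $x$ with the Cauchy–Schwarz inequality proves statement 2. ∎
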